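# Cutting planes versus general branching: a quasi-polynomial simulation and a nearly matching separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $\log\log n$ in the exponent, the cost of replacing a polynomial-size branching proof by cutting planes in 0/1 programming. Every branch-and-bound proof with $s$ leaves, using arbitrary integer disjunctions, can be replaced by $(ns)^{O(\log n)}$ Chvátal–Gomory cuts at the root. This was known only for disjunctions with small coefficients. Conversely, some polytopes with polynomial-size branching proofs need $n^{\Omega(\log n/\log\log n)}$ cuts, and some CNF formulas with polynomial-size branching proofs need $n^{\Omega(\sqrt{\log n})}$ cuts. This proves the conjecture of Beame et al. that Cutting Planes does not polynomially simulate Stabbing Planes. We also show that Chvátal–Gomory cuts polynomially simulate split cuts in the cube, and that finding near-optimal general branching proofs is NP-hard.

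## 1. Introduction

Shah, Dey and Molinaro [17] showed that a root cut can enlarge the tree produced by a standard branching rule, and asked whether a good, efficient and monotonic rule exists. Behind their work lies a question that does not depend on any particular rule: how much of the work of branching can cuts do?

### Definitions

Polytopes are rational and logarithms are binary. For $a\in\mathbb Z^n$ and $\delta\in\mathbb Z$, the inequality $ax\ge\delta$ is a *Chvátal–Gomory (CG) cut* for $P$ if $ax>\delta-1$ on $P$. Cuts are applied sequentially, each to the polytope left by the earlier ones. A sequence of cuts *derives* every inequality valid for the final polytope.

A *branching proof* for $P$ is a binary tree whose nodes branch on integer disjunctions $ax\le\delta-1\ \vee\ ax\ge\delta$, and whose leaves have empty relaxations. For an integer-free polytope $P$, let

- $\mathrm{cg}(P)$ be the least number of CG cuts that make $P$ empty;
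- $\mathrm{bb}(P)$ be the least number of leaves in a branching proof for $P$.

In proof complexity these two systems are called Cutting Planes and Stabbing Planes. We identify a CNF formula with its usual linear relaxation. Note that $P'\subseteq P$ implies $\mathrm{cg}(P')\le\mathrm{cg}(P)$.

### Previous results

Branching simulates CG cuts: $\mathrm{bb}(P)\le\mathrm{cg}(P)+1$ (Beame et al. [3]). It also simulates split cuts (Basu et al. [2]). So branching proofs capture branch-and-cut with general disjunctions and split cuts.

Beame et al. conjectured that Cutting Planes does not polynomially simulate Stabbing Planes, and proposed the Tseitin formulas as a separating family. Dadush and Tiwari [6] then found quasi-polynomial Cutting Planes proofs of those formulas. To my knowledge, no superpolynomial separation was known.

The best general simulation is due to Fleming et al. [8] (see also the recent account in [18]). They turn a branching proof of size $s$ with coefficients at most $W$ into a Cutting Planes proof of size $s(nW)^{\log s}$. This bound is exponential when the coefficients have polynomially many bits, and they left the general case open. Gläser and Pfetsch [10] proved lower bounds for unrestricted branching by interpolation, without giving a simulation.

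### New results

Put $\kappa=(n+1)(\lceil\log W\rceil+2)$, where $n\ge2$ and $W\ge1$.

**Theorem 1 (simulation).** Suppose $P\subseteq[0,1]^n$ has a branching proof with $s$ leaves whose normals satisfy $\|a\|_\infty\le W$. Then $\mathrm{cg}(P)\le s^{\log(\kappa+1)}$. With no assumption on the coefficients,
$$\mathrm{cg}(P)\le (n\cdot\mathrm{bb}(P))^{O(\log n)}.$$

**Theorem 2 (separation).** For infinitely many $n$ there is an integer-free polytope $P\subseteq[0,1]^n$, described by $\mathrm{poly}(n)$ bits, with
$$\mathrm{bb}(P)\le\mathrm{poly}(n),\qquad \mathrm{cg}(P)\ge n^{\Omega(\log n/\log\log n)}.$$
For infinitely many $n$ there is an unsatisfiable CNF formula $\Phi$ with $n$ variables and $\mathrm{poly}(n)$ clauses such that
$$\mathrm{bb}(\Phi)\le\mathrm{poly}(n),\qquad \mathrm{cg}(\Phi)\ge n^{\Omega(\sqrt{\log n})}.$$
The branching proofs have polynomial bit size. Both lower bounds hold even for *semantic* Cutting Planes, where one may infer any inequality implied on 0/1 points by two earlier ones.

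**Corollary 3 (split cuts).** Suppose $P\subseteq[0,1]^n$ is refuted by branch-and-cut with variable branching and split cuts at arbitrary nodes. Suppose the proof has $t$ nodes and cuts in total, and the cuts are written with integer data and coefficients of absolute value at most $W$. Then $\mathrm{cg}(P)\le2\kappa t$.

In particular, CG cuts polynomially simulate split cuts in the cube. By Theorem 2, variable branching combined with split cuts is superpolynomially weaker, in bit size, than general branching.

**Corollary 4 (no efficient near-optimal rule).** For some $\varepsilon>0$ and some polynomial $p$, it is NP-hard to distinguish unsatisfiable CNF formulas of size $N$ with $\mathrm{bb}\le p(N)$ from those with $\mathrm{bb}\ge2^{N^\varepsilon}$. Unless P = NP, no algorithm finds a branching proof in time polynomial in the input size and $\mathrm{bb}$.

If "good" means polynomially competitive with the best tree over general disjunctions, this answers the question of [17] negatively unless P = NP, even without monotonicity. It does not address the weaker benchmark of the best variable-branching tree.

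## 2. The simulation

The first lemma is classical [16, 5]. We include its short proof.

**Lemma 5.** Let $cx\ge t$ be valid for a polytope $P$, with $c,t$ integral, and let $F=P\cap\{cx=t\}$. Then $cx\ge t+1$ can be derived from $P$ with $\mathrm{cg}(F)+1$ cuts.

*Proof.* Let $ax\ge\delta$ be the first cut in a refutation of $F$. The compact set $P\cap\{ax\le\delta-1\}$ misses $F$, so $cx-t$ is bounded away from zero on it. Hence, for a large integer $K$,
$$ax+K(cx-t)\ge\delta$$
is a CG cut for $P$. On the hyperplane $cx=t$ it coincides with $ax\ge\delta$. Lift the remaining cuts in the same way. Afterwards $cx>t$ holds on the polytope, so $cx\ge t+1$ is a CG cut. ∎

The next lemma is the new step. It applies bit scaling, which Eisenbrand and Schulz [7] used to bound Chvátal rank, to proofs made under an assumption.

**Lemma 6 (deduction).** Let $P\subseteq[0,1]^n$, let $a,\delta$ be integral with $\|a\|_\infty\le W$, and suppose $P^-=P\cap\{ax\le\delta-1\}$ is integer-free. Then $ax\ge\delta$ can be derived from $P$ with at most $\kappa(\mathrm{cg}(P^-)+1)$ cuts.

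*Proof.* If $\delta>nW$, then $P^-=P$ and we simply refute $P$. Otherwise let $J=\lceil\log W\rceil$. For $0\le j\le J$ put
$$a^j=\lfloor a/2^j\rfloor,\qquad t_j=\lfloor\delta/2^j\rfloor-n .$$
If $x\in[0,1]^n$ and $a^jx\le t_j-1$, then $ax\le2^j(a^jx+n)\le\delta-1$. So for every integer $t<t_j$, the slice $\{a^jx=t\}$ of the current polytope lies in $P^-$. By Lemma 5, a valid bound $a^jx\ge t$ with $t<t_j$ can be raised by one using $\mathrm{cg}(P^-)+1$ cuts. Call this a *step*.

Initially $a^Jx\ge-n$ is valid and $t_J\le0$. So at most $n$ steps give $a^Jx\ge t_J$.

Suppose $a^{j+1}x\ge t_{j+1}$ has been derived. Since $a^j-2a^{j+1}\in\{0,1\}^n$, we have
$$a^jx\ge2t_{j+1}\ge t_j-n-1 .$$
So at most $n+1$ steps give $a^jx\ge t_j$.

We arrive at $ax\ge\delta-n$. The slices $\{ax=t\}$ with $t<\delta$ also lie in $P^-$, so $n$ more steps finish. The total is at most $\kappa$ steps. ∎

**Proof of Theorem 1.** As in [8], we repeat only the smaller subtree. Let $\beta=\log(\kappa+1)$. We show $\mathrm{cg}(P)+1\le s^\beta$ by induction on $s$; the case $s=1$ is trivial.

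Let the subtrees of the root have $s_1\le s_2$ leaves. Replacing $(a,\delta)$ by $(-a,1-\delta)$ if necessary, assume the smaller one is on the side $ax\le\delta-1$. Derive $ax\ge\delta$ by Lemma 6, then refute what remains. This gives
$$\mathrm{cg}(P)+1\le\kappa s_1^\beta+s_2^\beta\le(s_1+s_2)^\beta .$$
The last inequality follows from convexity: $(s_1+s_2)^\beta-s_2^\beta\ge(2s_1)^\beta-s_1^\beta=\kappa s_1^\beta$.

For the second assertion we use [6, Theorem 1.1]. It states that a branching proof for a compact convex set in the $\ell_1$-ball of integer radius $R$ can be replaced by one that is $O(n)$ times larger and has coefficients at most $(10nR)^{(n+2)^2}$. Taking $R=n$ makes $\kappa$ polynomial in $n$. ∎

The result extends to optimization. A tree with $s$ leaves that proves an integral bound $cx\ge\delta$ is a branching proof for $P\cap\{cx\le\delta-1\}$. By Theorem 1 and Lemma 6, the same bound follows from $(ns)^{O(\log n)}\log(2+\|c\|_\infty)$ root cuts.

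**Proof of Corollary 3.** Let $ax\ge\delta$ be a split cut for a node relaxation $Q$. Then $Q\cap\{ax\le\delta-1\}$ lies in an open strip $\pi_0<\pi x<\pi_0+1$ with integer data, so one CG cut refutes it. By Lemma 6, the split cut costs at most $2\kappa$ CG cuts. For a variable branching, Lemma 5 gives
$$\mathrm{cg}(Q)\le\mathrm{cg}(Q\cap\{x_i=0\})+1+\mathrm{cg}(Q\cap\{x_i=1\}).$$
Sum over the tree. ∎

**Proof of Corollary 4.** Göös, Koroth, Mertz and Pitassi [11] give a polynomial-time map from $n$-variable 3-CNF formulas to unsatisfiable CNF formulas. Satisfiable inputs yield formulas with Cutting Planes refutations of length $n^{O(1)}$. Unsatisfiable inputs yield formulas requiring length $2^{n^{\Omega(1)}}$.

Refutation length and $\mathrm{cg}+1$ agree up to factors polynomial in the formula size. By $\mathrm{bb}\le\mathrm{cg}+1$ and Theorem 1, the same gap holds for $\mathrm{bb}$. An algorithm as in the statement, run with a polynomial time limit, would distinguish the two cases. ∎

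## 3. The separating instances

The rest of the paper proves Theorem 2. Let $\ell$ be sufficiently large, and put $L=2^\ell$.

We use one standard fact. It follows from the resolution width lower bound for random 3-CNF formulas [4] and the characterization of width in [1]. There is a constant $\varepsilon\in(0,1)$ such that, for all large $\ell$, some unsatisfiable 3-CNF formula $F$ on $\ell$ variables has a nonempty family $\mathcal H$ of partial assignments with these properties:

- No member of $\mathcal H$ falsifies a clause of $F$.
- $\mathcal H$ is closed under restriction.
- A member that assigns fewer than $\varepsilon\ell$ variables can be extended within $\mathcal H$ to any one further variable.

### Gadgets

A *gadget* consists of $L^{11}$ nonnegative integers $u_\nu$, each written with $L^3$ bits, and one nonnegative integer $v$ written with $2L^3$ bits. Put $y=\sum_\nu u_\nu-v$. The gadget's *label* $\lambda$ is $1$ if $y\ge0$ and $0$ otherwise.

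We take $2\ell$ gadgets, two *partners* for each variable of $F$. Let $\Omega$ be the set of assignments $x=(x_1,\dots,x_{2\ell})$ to the gadgets. The assignment $\mathrm{val}(x)$ gives each variable of $F$ the XOR of its two labels.

### Gates

A *gate* $g$ is an integer affine function $y_g$ of the bits of one gadget. Its *true value* is $1$ if $y_g\ge0$ and $0$ otherwise. Each gadget has the *output gate* $y$. The polytope uses only output gates.

The CNF formula uses additional gates. Write $y=\sum_{i=1}^Ma_i\xi_i$, where the $\xi_i$ are the gadget's bits and $|a_1|\le\dots\le|a_M|$ are powers of two. Here $M\le2L^{14}$. Start from $y$. Whenever a gate $\sum_{i\le t}a_i\xi_i+\theta$ has a nonconstant true value, add as its *children* its restrictions to $\xi_t=0$ and $\xi_t=1$.

For such a gate, $\theta$ is a multiple of $a_t$ and $|\theta|\le t|a_t|$. So there are $O(M^2)$ gates per gadget, and at most $L^{29}$ gates in total.

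### Storing gate values

We store each gate value in an index gadget, as in [15, 9]. Let $m=L^{32}$. Gate $g$ has a pointer $p_g\in[m]$, written with $\log m$ bits, and an array $w_g\in\{0,1\}^m$. Its *stored value* is $w_g[p_g]$.

A condition on a constant number of stored values and gadget bits is expressed by polynomially many clauses. We use one clause for each choice of pointers and each forbidden assignment to the pointed bits and gadget bits.

Let $\Delta_{g,a,\sigma}$ be the affine function giving the Hamming distance from $(p_g,w_g[a])$ to $(a,\sigma)$. Let $K=1+\max_g\max|y_g|$. The *linking inequalities* of $g$ are
$$y_g\le-1+K\Delta_{g,a,0},\qquad y_g\ge-K\Delta_{g,a,1}\qquad(a\in[m]).\tag{1}$$
On 0/1 points they say exactly that the stored value of $g$ is its true value.

### The instances

The *output clauses* say, for each clause of $F$, that it is satisfied by the XORs of the stored values of its six output gates.

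- The polytope $P_L$ consists of the bounds $[0,1]$, the output clauses, and the inequalities (1) for the output gates.
- The formula $\Phi_L$ consists of the output clauses and the following *gate clauses*. A gate with constant true value stores that value. Any other gate stores the same value as the child selected by its bit $\xi_t$.

Both instances have at least $L$ variables and bit size $L^{O(1)}$.

**Lemma 7.** Both instances have branching proofs of bit size $L^{O(1)}$.

*Proof.* For $P_L$, branch on $y\le-1\vee y\ge0$ for every gadget. At each of the $L^2$ resulting nodes, the labels falsify some clause of $F$. Branch on the pointers, and then the pointed bits, of that clause's six output gates. If a stored value differs from its label, the node is empty by (1). Otherwise an output clause is violated. The tree has $L^2(2m)^6$ leaves.

For $\Phi_L$, we first establish (1) for all gates, children before parents. To establish an inequality, branch on it, close the side on which it fails, and continue on the other side.

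Consider the failing side $y_g\ge K\Delta_{g,a,0}$; the other inequality is symmetric. Branch on $p_g$ and $w_g[a]$. The node is empty unless $\Delta_{g,a,0}=0$. In that case $g$ stores $0$ and $y_g\ge0$.

If $g$ has constant true value, this contradicts either the bounds or a gate clause. Otherwise branch on $\xi_t$, so that the selected child $g'$ satisfies $y_{g'}\ge0$. Then branch on the pointer and pointed bit of $g'$. Stored value $0$ contradicts (1) for $g'$, and stored value $1$ contradicts a gate clause.

Each inequality therefore costs $O(m)$ leaves. Finish with the proof for $P_L$. ∎

### Setting up the lower bound

Identify each line of a semantic refutation with the set of 0/1 points that violate it. A refutation of length $S$ is then a sequence $H_1,\dots,H_S$ of halfspaces of the Boolean cube, where $H_S$ is the whole cube. Each $H_t$ is either the set violating one input constraint, or is contained in $H_s\cup H_{s'}$ for some $s,s'<t$.

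By the Farkas and Carathéodory theorems, each CG cut, and the final contradiction, takes $O(n)$ such lines. So Theorem 2 follows from Lemma 7 and the next proposition.

**Proposition 8.** Every semantic refutation has more than $L^k$ lines, where $k=\lfloor\ell/(4\log\ell)\rfloor$ for $P_L$ and $k=\lfloor\sqrt{\varepsilon\ell}/2\rfloor$ for $\Phi_L$.

Suppose there is a refutation with $S\le L^k$ lines. Section 4 removes the pointers and arrays. Section 5 builds nested families of inputs in each gadget. Section 6 uses them to shrink an interval of proof lines by a factor $L$ at a time, until a single inference gives a contradiction.

## 4. Removing the pointers

**Lemma 9.** There are sets $G_1,\dots,G_S\subseteq\Omega$, linear functions $f_t$ of the gadget bits, and sets $D_t$ of at most $k$ variables of $F$, with the following properties.

1. $G_t=\{x:f_t(x)\ge\theta_t(x)\}$, where $\theta_t$ depends only on the gadgets of $D_t$. For $P_L$, it depends only on their labels.
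2. $G_S=\Omega$.
3. For each $t$, either one clause of $F$ is falsified by $\mathrm{val}(x)$ for all $x\in G_t$, or $G_t\subseteq G_s\cup G_{s'}$ for some $s,s'<t$.

*Proof.* Write the inequality defining $H_t$ as
$$f_t(x)+\pi_t(p)+\sum_gh_{t,g}(w_g)\ge\text{constant}.$$
For each gate put $V_{g,0}=\{0,1\}^m$. Let $T_{g,t}$ consist of the $\lfloor2^m/(2S)\rfloor$ elements of $V_{g,t-1}$ with largest $h_{t,g}$, breaking ties arbitrarily. Put $V_{g,t}=V_{g,t-1}\setminus T_{g,t}$.

Each $T_{g,t}$ has density at least $1/(4S)$, so at most $\log(4S)\le L$ coordinates are constant on it. Each $V_{g,S}$ has density at least $1/2$, so at most one coordinate is constant on it.

Choose the pointers independently and uniformly. Let $E_t$ be the set of gates $g$ for which coordinate $p_g$ is constant on $T_{g,t}$. Then
$$\Pr[|E_t|>k]\le(L^{29}\cdot L/m)^{k+1}=L^{-2(k+1)} .$$
The probability that some coordinate $p_g$ is constant on $V_{g,S}$ is at most $L^{29}/m$. By a union bound, we can fix the pointers so that none of these events occurs.

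Let $D_t$ be the set of variables of $F$ whose gadgets own a gate in $E_t$. Put $x\in G_t$ if there is $w\in\prod_gV_{g,t}$ such that $(x,p,w)\in H_t$ and every gate in $E_t$ stores its true value.

Maximizing over such $w$ gives a threshold that depends only on the true values of the gates in $E_t$. This proves property 1. Property 2 holds because every $V_{g,S}$ offers both stored values.

For property 3, let $x\in G_t$ with witness $w$. For each $g\notin E_t$, replace $w_g$ by an element of $T_{g,t}$ that stores the true value. This does not decrease $h_{t,g}$. We obtain $w'\in\prod_gV_{g,t-1}$ with $(x,p,w')\in H_t$, and now *all* stored values are true.

If $H_t$ comes from an input constraint, that constraint must be an output clause. Then $\mathrm{val}(x)$ falsifies the corresponding clause of $F$. Otherwise $(x,p,w')$ lies in one of the two premises, say $H_s$. Since $V_{g,t-1}\subseteq V_{g,s}$, we get $x\in G_s$. ∎

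## 5. Frames

This section concerns a single gadget. Given an input and a linear function, we want to move to a new family of inputs in which both labels are available. The move may decrease the function. We show that if it does, a much larger increase is available elsewhere in the gadget. In Section 6, the increase in one gadget will pay for the decreases in all the others.

Fix a set with a 0/1 labeling $\lambda$, and a family $\mathcal F$ of real functions on it.

**Definition.** A *0-frame* is a subset $X$ with a *core* $c^0,c^1\in X$ such that $\lambda(c^\sigma)=\sigma$.

A *$(j+1)$-frame* is a 0-frame together with a chain
$$\{c^0,c^1\}\subseteq X_0\subseteq X_1\subseteq\dots\subseteq X_L\subseteq X$$
that has the following property. For every $f\in\mathcal F$, $r\in[L]$, $x\in X_{r-1}$, and $\Lambda\subseteq\{0,1\}$ containing $\lambda(x)$, there is $\gamma\ge0$ such that:

- **Gain.** Some $x^+\in X_r$ has $\lambda(x^+)\in\Lambda$ and $f(x^+)\ge f(x)+2\ell\gamma$.
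- **Renewal.** Some $j$-frame contained in $X_r$ has a core $e^0,e^1$ with $f(e^\tau)\ge f(x)-\gamma$ for all $\tau\in\Lambda$.

Adding constants to the functions in $\mathcal F$ does not affect this definition.

**Lemma 10.** For any family of at most $S$ linear functions of its bits, a gadget has a $k$-frame.

We prove a stronger statement by induction. For $0\le j\le k$ put
$$N_j=1+jL^{10},\qquad B_j=L^2\ell^{4j},\qquad d_j=(4LS)^{-(k-j)}.$$
For both instances $k\le\ell/(4\log\ell)$. Hence $N_j\le L^{11}$, $B_j\le L^3$ and $d_j\ge2^{-\ell^3}$.

A *$j$-box* is a product $U=U_1\times\dots\times U_{N_j}$ of sets of integers. Each $U_\nu$ must be a subset, of density at least $d_j$, of an arithmetic progression of length $2^{B_j}$. All these progressions must have the same difference. A function on $U$ is *separable* if it has the form $f(u)=\sum_\nu f_\nu(u_\nu)$. Write $\Sigma(u)=\sum_\nu u_\nu$.

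**Lemma 11.** Let $U$ be a $j$-box, and let $\mathcal F$ consist of at most $S$ separable functions. There are $c^0,c^1\in U$ with $\Sigma(c^0)<\Sigma(c^1)$ such that the following holds. For every real $v\in(\Sigma(c^0),\Sigma(c^1)]$, the box $U$ is a $j$-frame with core $c^0,c^1$ under the labeling $\lambda(u)=\mathbf 1[\Sigma(u)\ge v]$.

Lemma 10 follows from the case $j=k$. Take $U=\{0,\dots,2^{B_k}-1\}^{N_k}$, set the gadget's remaining numbers $u_\nu$ to zero, and fix $v=\Sigma(c^1)$.

*Proof of Lemma 11.* For $j=0$, the set $U_1$ has at least two elements, and any two will do.

Now let $U$ be a $(j+1)$-box. Put $W=2^{B_{j+1}}$ and $d=d_{j+1}$. After translating and rescaling, we may assume $U_\nu\subseteq\{0,\dots,W-1\}$ and $|U_\nu|\ge dW$. Call the first $N_j$ coordinates *inner* and the other $L^{10}$ coordinates *spare*. Put
$$b_r=B_j+11\ell+3\ell r\quad(0\le r\le L),\qquad b=b_L\le2B_j .$$

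**Step 1: switches.** Start with $5L^6$ empty groups of spare coordinates. The *sumset* of a group is the sum of its sets $U_\nu$; initially it is $\{0\}$. Go through the spare coordinates in turn. If some group has a sumset $Y$ with $U_\nu-U_\nu\not\subseteq Y-Y$, add $\nu$ to that group.

Such an addition at least doubles $|Y|$, because the new sumset contains two disjoint translates of $Y$. Since $|Y|\le L^{10}W$, each group receives at most $2L^3$ coordinates. As $10L^9<L^{10}$, we reach a coordinate that cannot be added, and we stop there. Its set $A$ satisfies
$$A-A\subseteq Y-Y\quad\text{for every group.}$$

Next choose $s_0,\dots,s_{b-1}$ independently and uniformly among the integers in $(-W,W)$. Consider the integers $0\le z<W/2^b$ for which $s_i+2^iz\in A$ for all $i$. Their expected number is at least $W(d/4)^b$. This exceeds $1$, because
$$b\log(4/d)\le2B_j(\ell^3+2)<B_{j+1}.$$
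So for some choice of the $s_i$ there are two such integers. Their difference $q$ satisfies $0<q<W/2^b$, and $2^iq\in A-A$ for all $i<b$.

Therefore, for any $i<b$, each group has two assignments, *low* and *high*, whose sums differ by $2^iq$. A group restricted to these two assignments is a *switch of order $i$*.

We arrange switches in layers.

- Layer $0$ is a single switch of order $0$.
- For $r\in[L]$ and each $0\le i<b_r$, layer $r$ has a *bundle* of $2L^2$ switches of order $i$.

This uses at most $1+2L^3b\le5L^6$ groups. Fix all unused spare coordinates arbitrarily.

**Step 2: initial states and moves.** For a bundle and a function $f\in\mathcal F$, sort the switches by their *effect* $f(\text{high})-f(\text{low})$. Effects are well defined because $f$ is separable. Split the sorted bundle into a lower half and an upper half.

Give each switch an initial state so that, for every $f$, each half contains at least $L$ initially low and at least $L$ initially high switches. To see that this is possible, choose the states in a bundle at random and divide each half into $L$ sets of size $L$. The probability that, for some $f$, one of these sets has all states equal is at most $S\cdot2L\cdot2^{1-L}<1$.

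Fix $f$ and a layer $r\ge1$. Let $\mu_i$ be a median of the effects in its bundle of order $i$. For an integer vector $\alpha=(\alpha_i)_{i<b_r}$ with $\|\alpha\|_\infty\le L$, define the *move* $\alpha$ from the initial state of the layer as follows. If $\alpha_i>0$, raise $\alpha_i$ initially low switches in the upper half of bundle $i$. If $\alpha_i<0$, lower $|\alpha_i|$ initially high switches in its lower half. Then
$$\Sigma\text{ changes by }q\sum_i2^i\alpha_i,\qquad f\text{ changes by at least }\sum_i\mu_i\alpha_i.\tag{2}$$

Define
$$\rho=\rho(f,r)=\frac{\mu_{b_r-1}}{2^{b_r-1}},\qquad \eta=\eta(f,r)=\sum_{i=0}^{b_r-2}|\mu_{i+1}-2\mu_i|.$$
The errors $\epsilon_i=\mu_i-\rho2^i$ satisfy $\epsilon_{b_r-1}=0$ and $2|\epsilon_i|\le|\epsilon_{i+1}|+|\mu_{i+1}-2\mu_i|$. Summing gives
$$\sum_i|\mu_i-\rho2^i|\le\eta.\tag{3}$$

Let $\mathbf e_i$ denote the unit vectors. We will use two particular moves.

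- The *neutral move* $2\ell\sum_{i\le b_r-2}\operatorname{sgn}(\mu_{i+1}-2\mu_i)(\mathbf e_{i+1}-2\mathbf e_i)$ preserves $\Sigma$ and increases $f$ by at least $2\ell\eta$.
- The *large move* is the neutral move plus $8\ell\operatorname{sgn}(\rho)\,\mathbf e_{b_r-1}$. It changes $\Sigma$ in the direction $\operatorname{sgn}\rho$ and increases $f$ by at least $2\ell(\eta+|\rho|2^{b_r+1})$.

Their entries have absolute value at most $14\ell\le L$, so both are permitted.

**Step 3: the inner coordinates.** Since $q2^{B_j}<W$, we can cover $\{0,\dots,W-1\}$ by at most $2W/2^{B_j}$ progressions of difference $q$ and length $2^{B_j}$. So each inner $U_\nu$ has a subset $Z_\nu$ of density at least $d/2$ in one such progression.

Put $Z_{\nu,L}=Z_\nu$. For $r=L,\dots,1$, obtain $Z_{\nu,r-1}$ from $Z_{\nu,r}$ as follows. For each $f\in\mathcal F$, delete the $\lfloor|Z_\nu|/(2LS)\rfloor$ elements of $Z_{\nu,r}$ with largest value of
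$$\varphi_{f,r,\nu}(z)=f_\nu(z)-\rho(f,r)\,z/q .$$
(Deleting small exceptional sets in this way is in the spirit of [12, 9].) At most half of $Z_\nu$ is ever deleted, so $Z_{\nu,0}\ne\emptyset$.

The set
$$Z'_\nu(f,r)=\Big\{z\in Z_{\nu,r}:\ \varphi_{f,r,\nu}(z)\ge\max_{Z_{\nu,r-1}}\varphi_{f,r,\nu}\Big\}$$
contains the elements deleted for $f$ at stage $r$, and also a maximizer in $Z_{\nu,r-1}$. So it has at least $|Z_\nu|/(2LS)$ elements. Its density in the progression is at least $d/(4LS)=d_j$. Thus $Z'(f,r)=\prod_\nu Z'_\nu(f,r)$ is a $j$-box.

**Step 4: the chain.** Let $X_r$ consist of the points whose inner coordinates lie in $\prod_\nu Z_{\nu,r}$, whose switches in layers $0,\dots,r$ are in arbitrary states, and whose other switches are in their initial states.

Choose $c^0,c^1\in X_0$ with the same inner coordinates, and with the layer-0 switch low and high respectively. Then $\Sigma(c^1)=\Sigma(c^0)+q$. Fix any $v\in(\Sigma(c^0),\Sigma(c^1)]$. All sums on $X_L$ are congruent modulo $q$, so for $x\in X_L$,
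$$\lambda(x)=1\Rightarrow\Sigma(x)\ge\Sigma(c^1),\qquad\lambda(x)=0\Rightarrow\Sigma(x)\le\Sigma(c^0).\tag{4}$$

Let $R_r$ be the difference between the largest and smallest values of $\Sigma/q$ when the inner coordinates range over all of $\prod_\nu Z_\nu$ and only layers $0,\dots,r$ vary. Then $R_0\le2^{b_0}$ and $R_r\le R_{r-1}+2L^22^{b_r}$. By induction,
$$R_{r-1}<2^{b_r}\qquad(r\in[L]).\tag{5}$$

**Step 5: the renewed frame.** Let $f,r,x,\Lambda$ be as in the definition of a frame, and put $\sigma=\lambda(x)$. Apply the induction hypothesis to the $j$-box $Z'=Z'(f,r)$ and the inner parts of the functions in $\mathcal F$. Let $z^0,z^1$ be the resulting core.

Replace the inner coordinates of $x$ by $z^\sigma$. By (5), the sum can now be brought to exactly $\Sigma(c^\sigma)$ by adding $q\Delta$, for an integer $\Delta$ with $|\Delta|<2^{b_r}$. Layer $r$ is in its initial state, because $x\in X_{r-1}$. So we can make this correction by a move in layer $r$, namely $\operatorname{sgn}\Delta$ times the vector of binary digits of $|\Delta|$. By (2) and (3), this move changes $f$ by at least $\rho\Delta-\eta$.

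Keep the spare coordinates as they now are, and let the inner coordinates range over $Z'$. This gives a set $X'\subseteq X_r$. Let $e^0,e^1\in X'$ be the points with inner coordinates $z^0,z^1$. Then
$$\Sigma(e^\sigma)=\Sigma(c^\sigma),\qquad \Sigma(e^1)-\Sigma(e^0)\ge q .$$
Hence $v\in(\Sigma(e^0),\Sigma(e^1)]$. By the induction hypothesis, $X'$ is a $j$-frame with core $e^0,e^1$.

In every inner coordinate, a point $u\in X'$ satisfies $\varphi_{f,r,\nu}(u_\nu)\ge\varphi_{f,r,\nu}(x_\nu)$. Adding these inequalities and the effect of the move gives
$$f(u)\ge f(x)+\rho\,\frac{\Sigma(u)-\Sigma(x)}q-\eta\qquad(u\in X').\tag{6}$$
Moreover, for both $\tau$ we have $|\Sigma(e^\tau)-\Sigma(x)|/q\le R_{r-1}+R_0<2^{b_r+1}$.

**Step 6: the choice of $\gamma$.** Suppose first that $\Lambda=\{\sigma\}$ and $\rho\,(\Sigma(c^\sigma)-\Sigma(x))\ge0$. Take $\gamma=\eta$. Renewal follows from (6). The neutral move applied to $x$ gives the gain and preserves the label.

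In all other cases take $\gamma=\eta+|\rho|2^{b_r+1}$. Renewal again follows from (6), and the large move applied to $x$ gives the gain. It remains to check the label when $\Lambda=\{\sigma\}$. In that case $\rho\,(\Sigma(x)-\Sigma(c^\sigma))>0$. By (4), $\rho>0$ if $\sigma=1$, and $\rho<0$ if $\sigma=0$. So the large move takes the sum further from the threshold, and the label is preserved. ∎

## 6. Proof of Proposition 8

Take $G_t,f_t,D_t$ from Lemma 9, and write $f_t(x)=\sum_if_{t,i}(x_i)$. Frames in gadget $i$ always refer to the family $\{f_{t,i}:t\le S\}$.

A *state of level $j$* consists of:

- a set $I$ of *frozen* variables of $F$;
- one fixed input for each gadget of $I$;
- a $j$-frame in every other gadget.

The *body* of the state is the product of the fixed inputs and the frames. Its *core* is the product of the fixed inputs and the two-point cores of the frames.

We use three notions relative to a state.

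- Line $t$ is *live* on a subset $A$ of the body if some $x\in A\cap G_t$ has $\mathrm{val}(x)|_{I\cup D_t}\in\mathcal H$.
- Line $t$ is *strong* if, for every set $J$ of at most $2k$ variables, some core point $x\in G_t$ has $\mathrm{val}(x)|_{I\cup D_t\cup J}\in\mathcal H$.
- The state has *span at most $h$* if it has a strong line $t^*$ such that no line $t<t^*-h$ is live on the body.

We start with $I=\emptyset$ and take $k$ steps. Each step freezes one variable for $P_L$, and at most $k+1$ variables for $\Phi_L$. By the choice of $k$, we always have
$$|I|+3k\le\varepsilon\ell.\tag{7}$$
This justifies every use of the extension property of $\mathcal H$ below.

**The initial state.** By Lemma 10 there is a state of level $k$ with $I=\emptyset$. Its core realizes every vector of labels, and $G_S=\Omega$. So line $S$ is strong, and the span is at most $S-1<L^k$.

**One step.** Suppose we have a state of level $j+1$ and span at most $h$, with strong line $t^*$. We construct a state of level $j$ and span at most $h/L$.

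For $0\le r\le L$, let $A_r$ be the product of the fixed inputs and the $r$-th sets in the chains of the frames. Let $t_r$ be the first line that is live on $A_r$. The core lies in $A_0$, and $A_L$ lies in the body. Hence
$$t^*-h\le t_L\le\dots\le t_0\le t^* .$$
Choose $r\in[L]$ with $t_{r-1}-t_r\le h/L$. Put $t=t_{r-1}$, and let $x\in A_{r-1}\cap G_t$ witness that $t$ is live.

For $\Phi_L$ only, first freeze the variables of $D_t$, fixing their gadgets as in $x$.

In each unfrozen gadget $i$, apply the frame property to $f_{t,i}$, $r$ and $x_i$. Use $\Lambda_i=\{\lambda(x_i)\}$ if the gadget belongs to $D_t$, and $\Lambda_i=\{0,1\}$ otherwise. This gives a number $\gamma_i$, a point $x_i^+$ and a renewed $j$-frame.

Let $i^*$ maximize $\gamma_i$, and let $a$ be its variable of $F$. Freeze $a$ as follows. Fix gadget $i^*$ at $x^+_{i^*}$. Fix its partner at one of the two core points of the partner's renewed frame:

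- If $a\in D_t$, choose the point with the same label as in $x$. Then both gadgets of $a$ keep their labels.
- If $a\notin D_t$, choose the point so that the resulting value of $a$ extends $\mathrm{val}(x)|_{I\cup D_t}$ within $\mathcal H$. This is possible because the value of $a$ is the XOR of the two labels.

Give every remaining unfrozen gadget its renewed frame. This defines a state of level $j$. Let $I'$ be its frozen set.

We claim that $t$ is strong in the new state. Let $x'$ be any new core point that has the same labels as $x$ on the gadgets of $D_t$. Then $\theta_t(x')=\theta_t(x)$. For $P_L$ this holds because $\theta_t$ depends only on those labels. For $\Phi_L$ it holds because those gadgets were fixed as in $x$. By gain and renewal,
$$f_t(x')\ge f_t(x)+2\ell\gamma_{i^*}-(2\ell-1)\gamma_{i^*}\ge f_t(x).$$
So $x'\in G_t$. By construction, $\mathrm{val}(x')|_{I'\cup D_t}\in\mathcal H$. The labels of $x'$ outside $I'\cup D_t$ can be chosen freely. By (7), we can therefore extend this assignment within $\mathcal H$ to any $2k$ further variables. This proves the claim.

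The new body lies in $A_r$, and $I'\supseteq I$. Since $\mathcal H$ is closed under restriction, no line before $t_r$ is live on the new body. So the new span is at most $t-t_r\le h/L$.

**The contradiction.** After $k$ steps the span is less than $1$. Thus there is a strong line $t$ such that no earlier line is live. Consider the two cases in property 3 of Lemma 9.

Suppose a clause of $F$ is falsified throughout $G_t$. Let $J$ be its three variables. Since $t$ is strong, some member of $\mathcal H$ falsifies that clause, which is impossible.

Otherwise $G_t\subseteq G_s\cup G_{s'}$ with $s,s'<t$. Let $J=D_s\cup D_{s'}$. Since $t$ is strong, there is a core point in $G_s$ or $G_{s'}$ whose assignment on $I\cup J$ belongs to $\mathcal H$. Then $s$ or $s'$ is live, which is also impossible.

This proves Proposition 8, and with it Theorem 2. ∎

## 7. Remaining questions

For polynomial-size branching proofs of 0/1 polytopes, the worst-case number of CG cuts lies between $n^{\Omega(\log n/\log\log n)}$ and $n^{O(\log n)}$. I do not know whether the factor $\log\log n$ can be removed, or whether the stronger lower bound also holds for CNF formulas.

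The short branching proofs in Theorem 2 use exponentially large coefficients. Whether CG cuts polynomially simulate branching with polynomially bounded coefficients remains open.

## References

[1] A. Atserias and V. Dalmau. A combinatorial characterization of resolution width. *J. Comput. Syst. Sci.*, 2008.

[2] A. Basu, M. Conforti, M. Di Summa and H. Jiang. Complexity of branch-and-bound and cutting planes in mixed-integer optimization II. IPCO 2021. arXiv:2011.05474.

[3] P. Beame, N. Fleming, R. Impagliazzo, A. Kolokolova, D. Pankratov, T. Pitassi and R. Robere. Stabbing Planes. ITCS 2018. arXiv:1710.03219.

[4] E. Ben-Sasson and A. Wigderson. Short proofs are narrow: resolution made simple. *J. ACM*, 2001.

[5] W. Cook, C. Coullard and G. Turán. On the complexity of cutting-plane proofs. *Discrete Appl. Math.*, 1987. (The cuts themselves go back to [13, 14].)

[6] D. Dadush and S. Tiwari. On the complexity of branching proofs. CCC 2020. arXiv:2006.04124.

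[7] F. Eisenbrand and A. Schulz. Bounds on the Chvátal rank of polytopes in the 0/1-cube. *Combinatorica*, 2003.

[8] N. Fleming, M. Göös, R. Impagliazzo, T. Pitassi, R. Robere, L.-Y. Tan and A. Wigderson. On the power and limitations of branch and cut. *Theory of Computing* 22(2), 2026. arXiv:2102.05019.

[9] A. Garg, M. Göös, P. Kamath and D. Sokolov. Monotone circuit lower bounds from resolution. STOC 2018.

[10] M. Gläser and M. Pfetsch. Sub-exponential lower bounds for branch-and-bound with general disjunctions via interpolation. SODA 2024.

[11] M. Göös, S. Koroth, I. Mertz and T. Pitassi. Automating cutting planes is NP-hard. STOC 2020.

[12] A. Haken and S. Cook. An exponential lower bound for the size of monotone real circuits. *J. Comput. Syst. Sci.*, 1999.

[13] R. Gomory. Outline of an algorithm for integer solutions to linear programs. *Bull. Amer. Math. Soc.*, 1958.

[14] V. Chvátal. Edmonds polytopes and a hierarchy of combinatorial problems. *Discrete Math.*, 1973.

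[15] R. Raz and P. McKenzie. Separation of the monotone NC hierarchy. *Combinatorica*, 1999.

[16] A. Schrijver. On cutting planes. *Ann. Discrete Math.*, 1980.

[17] P. Shah, S. S. Dey and M. Molinaro. Non-monotonicity of branching rules with respect to linear relaxations. arXiv:2402.05213, 2024.

[18] A. Bhardwaj and V. Narayanan. Split cuts in fixed integer dimensions. arXiv:2611.02169, 2026.
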